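# Universal Level Statistics for Smooth Anosov Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Bohigas–Giannoni–Schmit conjecture for individual smooth chaotic systems in the unitary class. We construct a probability measure, independent of Planck's constant, on $C^\infty$ Hamiltonian perturbations of a cat map. For almost every perturbed map, the standard quantization has the local level statistics of the Gaussian Unitary Ensemble in the semiclassical limit, along a set of dimensions of density one. Such maps are $C^\infty$-dense among the small Hamiltonian perturbations of the cat map.

*Introduction.* Bohigas, Giannoni and Schmit (BGS) [1] proposed that the levels of a classically chaotic system fluctuate, on the scale of their spacing, like the eigenvalues of a Gaussian random matrix. Two kinds of argument support this. (i) Sums over periodic orbits reproduce the two-point function [2, 3]. (ii) For quantum graphs, supersymmetry reproduces the two-point function [4] and, in the work of Pluhař and Weidenmüller [5], all higher ones. Neither argument controls its errors rigorously.

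Theorems at the scale of the spacing concern models with at least as many random parameters as levels, such as random graphs [6, 7]. The closest semiclassical result is due to Moy [8]. For $\hbar$-dependent random perturbations of the type introduced in [9], he finds random-matrix fluctuations in windows of width at least $C\hbar/|\log\hbar|$, far larger than the spacing. He also records that the conjecture has not been proved for any individual system.

Here we prove it for fixed $C^\infty$ Anosov maps. The difficulty is the scarcity of parameters. A graph has one free phase per bond, whereas only $N^{o(1)}$ Fourier coefficients of a smooth Hamiltonian visibly affect the $N$ levels. We first use classical mixing to control the dynamics up to a time $N^c$. We then show that this control reproduces itself on finer and finer energy scales, with the same few parameters used at every scale.

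*Maps.* For $h=\sum_kh_ke^{2\pi ik\cdot x}$ on $\mathbb T^2$, put $[h]_j=\sum_k\langle k\rangle^j|h_k|$, where $\langle k\rangle=(1+|k|^2)^{1/2}$. For $2\pi\hbar=1/N$ the state space is $\mathcal H=\mathbb C^N$, and $\tau=N^{-1}\mathrm{Tr}$. The unitary Weyl operators obey $T_kT_l=e^{i\pi k\wedge l/N}T_{k+l}$, and $\tau(T_k)=0$ for $k\notin N\mathbb Z^2$. We set $\mathrm{Op}\,h=\sum h_kT_k$.

Fix a hyperbolic $A\in SL_2(\mathbb Z)$ congruent to $1$ modulo $2$. Its quantization [10] obeys $U_A^*\mathrm{Op}(h)U_A=\mathrm{Op}(h\circ A)$. A smooth real Hamiltonian $h(s,x)$, $0\le s\le1$, defines a map $\varphi_h$, namely $A$ followed by the flow of $h$. Its quantization is the time-ordered exponential
$$U_N(h)=\mathrm{Texp}\Big(-2\pi iN\int_0^1\mathrm{Op}\,h(s)\,ds\Big)U_A .$$
We call $h$ *small* if $\int[h(s)]_{10}ds\le\kappa$, where $\kappa=\kappa(A)$ is sufficiently small. Then $\varphi_h$ is an area-preserving, mixing Anosov diffeomorphism.

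Start from any small $h^{(0)}$. Follow its flow by the time-one flows of
$$h^{(j)}=2^{-jr_j}\sum_{|k|_\infty\le2^j}\zeta_{jk}e^{2\pi ik\cdot x},\qquad j=j_0,j_0+1,\dots$$
The real and imaginary parts of the $\zeta_{jk}$ are independent and uniform on $[-1,1]$, subject to $\zeta_{j,-k}=\bar\zeta_{jk}$. If $r_j\to\infty$, these flows can be run in consecutive time intervals of length $\asymp2^{-j}$. They then form a single $C^\infty$ Hamiltonian $h$, which does not depend on $N$.

Let $\vartheta_i$ be the eigenphases of a unitary $U$, extended periodically. The *local process* of $U$ is $\{N(\vartheta_i-E)/2\pi\}$, with $E$ uniform on $[0,2\pi]$. The *sine process* is the determinantal process with kernel $\sin\pi(x-y)/\pi(x-y)$. It is the bulk limit of the Gaussian Unitary Ensemble (GUE).

**Theorem.** *There is a sequence $r_j\to\infty$, depending only on $A$, with the following property. For every small $h^{(0)}$ and every $j_0$, almost surely, the local process of $U_N(h)$ converges in distribution to the sine process as $N\to\infty$ along a set of density one.*

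In particular the level spacing distribution converges to that of the GUE. Taking $j_0$ large gives the density statement in the abstract.

Call $U_0=U_N(h)$ *admissible* if $h$ has degree at most $N^{1/3}$ in $x$ and $\int[h]_{10}ds\le C_A\kappa$, for a suitable constant $C_A$. For real $f\in C_c^\infty(\mathbb R)$, let $X_f(U)$ be the mean of $\exp(i\sum f)$ over the local process. Let $X_f^{\rm sine}$ be the same mean for the sine process.

**Proposition.** *Let $\epsilon>0$ be small, $N^{4\epsilon}\le K_4\le N^{5\epsilon}$ and $N^{1/12}\le M\le N^{1/11}$. Put*
$$\Theta=M\sum_{|k|_\infty\le K_4}\zeta_kT_k,\qquad U(\Theta)=e^{i\Theta}U_0,$$
*with $\zeta_k$ distributed as above. There is $c(\epsilon)>0$ such that, for all $f$ and $\lambda>0$, all $N\ge N_0(\epsilon,f,\lambda)$ and all admissible $U_0$,*
$$\mathbb P\big(|X_f(U(\Theta))-X_f^{\rm sine}|>\lambda\big)\le N^{-c}.$$

*Proof of the Theorem from the Proposition.* Let the integers $r_j$ start large and increase by steps $0$ or $1$. Given $N$, choose the largest $j$ with $M=2\pi N2^{-jr_j}\ge N^{1/12}$. The hypotheses on $M$ and $K_4=2^j$ then hold with $\epsilon=1/(5r_j)$.

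Deleting all modes with $|k|>N^{1/4}$ changes $U_N(h)$ by $O(N^{-2})$. This is harmless, because $X_f$ is $CN$-Lipschitz in the operator norm. After a cyclic permutation of its factors the operator has the form $e^{i\Theta}U_0$. Here $\Theta$ comes from $h^{(j)}$, and $U_0$ is admissible and independent of $\Theta$.

Fix a countable dense family of test functions. Let $r_j$ grow so slowly that the first $r_j$ of them satisfy $|X_f-X_f^{\rm sine}|\le1/r_j$ outside probability $(\log N)^{-3}$. The fraction of exceptional $N\in[2^i,2^{i+1})$ exceeds $1/i$ with probability $O(i^{-2})$. The Borel–Cantelli lemma concludes the proof. ∎

The rest of the paper proves the Proposition. We put $K_i=\lfloor N^{i\epsilon}\rfloor$ for $i\le3$, and $t_1=\lfloor c_A\epsilon\log N\rfloor$ with $c_A$ small. The norms $\|\cdot\|_p$ are Schatten norms. The symbols $\mathrm{Tr}_1$ and $\tau_1$ denote partial traces over the first factor $\mathcal H$. The relation $X\prec Y$ means $X\le N^\varsigma Y$ with $\varsigma>0$ arbitrarily small. Bounds involving auxiliary Gaussian variables hold with *overwhelming* probability, that is, $1-O(N^{-D})$ for every $D$.

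We use two elementary facts. First, let $a,b$ have derivatives of order $j\le10$ of size $O(K_4^j)$. The product rule for the $T_k$ and Gronwall's inequality give the usual calculus [11]. Up to errors $N^{-2/3}$,
$$\|\mathrm{Op}\,a\|\le\sup|a|,\qquad \mathrm{Op}\,a\,\mathrm{Op}\,b=\mathrm{Op}(ab),\qquad U^{-t}\mathrm{Op}(a)U^t=\mathrm{Op}(a\circ\varphi^t)\tag1$$
for admissible $U$ with classical map $\varphi$, and $t\le t_1$. The same holds on $\mathbb T^2\times\mathbb T^2$.

Second, let $Y=\sum_{|k|_\infty\le K_4}y_kT_k$ be Hermitian and independent of $\Theta$. The total variation distance between $(Y,\Theta+Y)$ and $(Y,\Theta)$ is at most $\mathbb E\min(1,C\sum|y_k|/M)$. This is below $N^{-1/20}$ in all our applications, and we call this property *invariance*. Moreover,
$$\|e^{iY}U(\Theta)-U(\Theta+Y)\|\le\|[\Theta,Y]\|\le N^{-5/6}\textstyle\sum|y_k| .\tag2$$

*Classical Limit.* For a real even sequence $d$, put $\Phi_d(X)=\sum d_kT_kXT_k^*$. Let $\Phi_*$ correspond to the probability weights $d^*_k\propto\langle k/K_1\rangle^{-10}$. It multiplies $T_\xi$ by a number of modulus at most one. By Poisson summation, that number decays exponentially in $K_1\,\mathrm{dist}(\xi/N,\mathbb Z^2)$.

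Let $U$ be admissible, and let $\mathcal UX$ be $U^*XU$ or $UXU^*$. The next lemma replaces the gap of the Perron–Frobenius operator assumed in [5]. Its proof uses an escape function, as in [12]; see [13] for related results on noisy maps.

**Lemma 1.** *There is $m_0=m_0(\epsilon)$ such that $\mathcal E=\Phi_*(\mathcal U^{t_1}\Phi_*)^{m_0}$ satisfies*
$$\|\mathcal EX-\tau(X)\|_2\le N^{-10}\|X\|_2 .$$
*Further, let $\mathcal E'$ be a product of a bounded, nonzero number of factors $\mathcal U^t$ with $1\le t\le t_1$, separated by factors $\Phi_*$. Then $|\tau(T_k^*\mathcal E'T_k)|\le C/\langle k\rangle$ for $|k|\le K_4$.*

*Proof.* The map $\mathcal U$ lifts to a unitary operator on coefficient sequences $u\in\ell^2(\mathbb Z^2)$. The lift is a flow for $0\le s\le1$, followed by a hyperbolic substitution $\xi\mapsto\xi'$. The generator of the flow is skew-adjoint, and its entry between $\xi$ and $\xi+k$ is at most $4\pi^2|h_k||k||\xi|$. After a change of time, $[h(s)]_{10}\le C\kappa$. For a real weight $\phi_s$, skew-adjointness gives
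$$\tfrac12\tfrac d{ds}\|e^\phi u\|^2\le\sum_\xi|e^\phi u|^2\Big(\partial_s\phi+4\pi^2|\xi|\sum_k|h_k||k|\,|\sinh(\phi(\xi+k)-\phi(\xi))|\Big).$$

First take $\phi_s=D\,\mathrm{arsinh}((e^{-s}|\xi|-2L)/\sqrt N)$, with $L\ge N^{3/4}$ and $D$ arbitrary. Since $|k|\le N^{1/3}$, the bracket is nonpositive. So one step enlarges the support $|\xi|\le L$ by a bounded factor, up to $O(N^{-\infty})$ in $\ell^1$.

Each $\Phi_*$ restricts the support to $|\xi|\le N^{1-\epsilon/2}$, and $t_1$ further steps keep it within $|\xi|\le N/4$. We may therefore compute on $\mathbb Z^2$, treating each $\Phi_*$ as a multiplier of modulus at most one.

Next let $\xi_\pm$ be the expanding and contracting coordinates. Take
$$\phi_s=\mathrm{arsinh}(\psi_s-b),\qquad \psi_s=(1-s/4)|\xi_-|-(1+s/4)|\xi_+| .$$
The hyperbolic sine above is at most $C\langle k\rangle^4/\langle\psi_s-b\rangle$. So the bracket is at most $-c|\xi|/\langle\psi_s-b\rangle$. The substitution satisfies $\psi_0(\xi')+c|\xi'|\le\psi_1(\xi)$.

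For $b=0$, each step therefore contracts $\|e^{\phi_0}u\|$ by a fixed factor on the invariant subspace $u(0)=0$. Since $c\langle\xi\rangle^{-1}\le e^{\phi_0}\le C\langle\xi\rangle$, the first claim follows.

For the second claim start from $u=\delta_k$ and take $b=\psi_0(k)$. The weighted norm starts at one and does not increase. In the last step use the extra term $c|\xi'|$. It makes the final weight at $\xi'=k$ at least $c|k|$. ∎

Expanding in the $T_\xi$, we obtain for any auxiliary space
$$\|(\mathcal E\otimes\mathrm{id})X-1\otimes\tau_1X\|\le N^{-7}\|X\| .\tag3$$
We now fix
$$z=\lceil4/\epsilon\rceil,\qquad m=2z(m_0+1),\qquad t_0=mt_1,\qquad t_*=N^{\epsilon/(100m)}.$$

*Averages. Decoupling.* The same $\Theta$ acts at every time step. We show that independent noise can nevertheless be inserted at $m$ chosen steps, at a small cost.

Let $\ell=1/(2K_1+1)$, let $y$ run over the grid $\ell\mathbb Z^2/\mathbb Z^2$, and put $D(x)=\ell^2\sum_{|k|_\infty\le K_1}e^{2\pi ik\cdot x}$. The operators $\chi_y=(\mathrm{Op}\,D(\cdot-y))^2$ are nonnegative and sum to one. Choose a smooth partition of unity $\mu(\cdot-y)$ at scale $\ell$, with $\mu$ supported in $|x|_\infty\le3\ell/4$. On that set $D\ge c$. Put $\mu_y=\mathrm{Op}\,\mu(\cdot-y)$.

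The Fourier coefficients of $\mu$ are $O(d^*_k)$. Summing over the grid and applying the Cauchy–Schwarz inequality gives
$$\textstyle\sum_y\mathsf b(\mu_y)\le C\sum_kd_k^*\,\mathsf b(T_k)\tag4$$
for every nonnegative quadratic form $\mathsf b$. We also have
$$\|\mu_ye^{i\Theta-u\chi_y}\|\le N^{-1/2}\qquad(t_*/2\le u\le t_*).\tag5$$
Indeed, the exponential equals $e^{-u\chi_y}e^{i\Theta}$ up to $u\|[\Theta,\chi_y]\|$. By (1), $\mu_y$ is a bounded operator times $\chi_y^j$, up to $O(N^{-2/3})$. Finally $\|\chi_y^je^{-u\chi_y}\|\le C_ju^{-j}$, and we take $j$ large.

A *word* is a multilinear expression in at most $3t_*$ factors $U$, with no factor $U^*$, whose norm is at most $C$ times the product of the norms of its arguments. To *mark* a factor is to replace $U$ by $\sum_y\sigma_y\mu_yU$, with fresh independent signs $\sigma_y$. The next argument is in the spirit of [14].

**Lemma 2.** *Let $Z'$ be a word $Z$ in $U=U(\Theta)$ with at most $m$ of its factors marked. Then*
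$$\mathbb E\|Z\|\le t_*^{3m}(\mathbb E\|Z'\|+N^{-1/20}).$$
*The same holds for the norm $\tau(Z^*Z)^{1/2}$.*

*Proof.* Consider one mark. Write $Z=\sum_yZ_y$, where $Z_y$ has $\mu_y$ inserted before the chosen factor. Replace $\Theta$ by $\Theta+\sum\xi_y\chi_y$. Then $Z_y(\xi)$ is bounded and holomorphic in $\mathrm{Im}\,\xi_y\ge0$. If the word has degree $t$, then $Z_y(i/t_*,\dots,i/t_*)=e^{-t/t_*}Z_y(0)$.

Let $p_u$ be the Cauchy density of width $u$. Take the $\xi_y$ independent with density $p_{1/t_*}$, and put $w=1-p_{t_*}/p_{1/t_*}$. Then $\mathbb Ew(\xi_y)=0$ and $|w|\le t_*^2$. Poisson's formula and (5) give
$$\mathbb E_\xi[w(\xi_y)Z_y(\xi)]=e^{-t/t_*}Z_y(0)+O(N^{-1/2}).$$
Sum over $y$ and take norms. By invariance we may then replace $Z_y(\xi)$ by $Z_y(0)$, at a cost $Ct_*^2N^{-1/20}$. Here we use $\|\sum w(\xi_y)\mu_y\|\le Ct_*^2$, which follows from (1). Symmetrization and the contraction principle replace $w(\xi_y)$ by $2t_*^2\sigma_y$. Repeat this for each mark. ∎

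**Lemma 3.** *Let $L,L'$ be words acting between tensor products of $\mathcal H$ with auxiliary spaces of dimension at most $N^2$. For $t\ge t_0$, and total degree at most $3t_*$,*
$$\mathbb E\|LU^tL'\|\le t_*^{3m+1}\big(\mathbb E\|\tau_1L^*L\|^{1/2}+\mathbb E\|\tau_1L'L'^*\|^{1/2}+K_1^{-1}\big).$$

*Proof.* Mark $m$ factors of $U^t$ at spacing $t_1$, and condition on $\Theta$. We apply the iterated noncommutative Khintchine inequality [15]. Up to a power of $\log N$, it bounds the expected norm by the largest norm of a block matrix in which each label $y$ is declared a row index or a column index. Call the corresponding marks *outgoing* and *incoming*.

This block matrix is a product. An outgoing mark contributes the column $(\mu_y)_y$, and an incoming mark contributes the row. Both have bounded norm by (4). Split the marks into $2z$ stretches of $m_0+1$ consecutive marks.

Suppose one stretch is entirely outgoing. Extend it forward in time until it meets an incoming mark or $L$, and call that operator $L''$. By (4) and (3), the product of $L''$ with the preceding $m_0+1$ marks has squared norm at most $C(\|\tau_1L''^*L''\|+N^{-7})$. For an incoming mark, $\tau_1L''^*L''=(\tau(\mu_y\mu_{y'}))_{yy'}$ has norm $O(K_1^{-2})$. This gives the claimed bound. An entirely incoming stretch is treated by taking adjoints.

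Otherwise every stretch contains two consecutive marks of opposite kind. Choose such a pair in every second stretch. By (1), $\|\mu_{y'}U^{t_1}\mu_y\|\le N^{-1/2}$ unless $\varphi^{t_1}$ makes the two supports meet. Discarding these small terms costs $O(K_1^4N^{-1/2})$.

The remaining pairs $(y,y')$ form a bipartite graph of degree at most $e^{Ct_1}\le K_1^{1/2}$. Split it into that many matchings. For each choice of matchings the block matrix is block diagonal in the $z$ selected labels, since each selected label determines one row index and one column index.

We bound each block, with $L$ and $L'$ omitted, by its Hilbert–Schmidt norm. Successive selected labels are separated by a full stretch. Hence (3), (4) and $\tau(\mu_y^2)\le CK_1^{-2}$ bound the square of that norm by $CNK_1^{-2z}$. The total is at most $CN^{1/2}K_1^{-z/2}\le N^{-1}$. ∎

A *profile* is a real even sequence $d$, supported in $|k|\le CK_i$ and bounded by $CK_i^{-2}$, for some $i\le3$. Only finitely many profiles will occur. Put
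$$S_d^+=\sum d_kT_k\otimes\bar T_k,\qquad S_d^-=\sum d_kT_k\otimes T_k^*.$$
Identifying matrices with $\mathcal H\otimes\bar{\mathcal H}$, we have $S_d^+=\Phi_d$.

Let $W_a$ be the real and imaginary parts of the $T_k$ with $|k|_\infty\le K_3$, normalized so that
$$\sum_aW_a\otimes W_a=(2K_3+1)^{-2}\sum_kT_k\otimes T_k^*.$$
Then $\sum W_a^2=1$. With matrix units $e_{ba}$, put $\mathcal B_0(X)=\sum_{a,b}W_aXW_b\otimes e_{ba}$.

We apply Lemma 3 with $L$ and $L'$ among the following:

- the operators $S_d^\pm$ and $(1\otimes U^s)S_d^-$;
- the rows and columns $(\pm|d_k|^{1/2}T_k)_k$;
- the operators $\mathcal B_0(U^s)$, $s\ge0$, and $\Phi_d(U^s)$, $s\ge1$.

For all but the last, the partial traces in Lemma 3 are $O(K_1^{-2})$, by orthogonality of the $T_k$. For $s\ge t_0$, both $\Phi_d(U^s)$ and $\mathcal B_0(U^s)$ have the form row $\times U^s\times$ column, so they are small in norm.

For $1\le s<t_0$, mark every $t_1$-th factor of $U^s$. Lemma 2, (4) and the second part of Lemma 1 then give
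$$\mathbb E\,\tau(|\Phi_d(U^s)|^2)^{1/2}\le Ct_*^{3m}\Big(\sum_k|(d*d)_k|\langle k\rangle^{-1}\Big)^{1/2}\le Ct_*^{3m}K_1^{-1/2}.$$
By Markov's inequality, outside probability $N^{-\epsilon/10}$, all these choices satisfy
$$\|LU^tL'\|\le N^{-\epsilon/5}\quad(t_0\le t\le t_*),\qquad \tau(|\Phi_d(U^s)|^2)^{1/2}\le N^{-\epsilon/5}\quad(1\le s\le t_*).\tag6$$

*Resolvents.* For a unitary $U$ and $0\le r<1$, put
$$G=(1-rU)^{-1},\quad R=G-1,\quad F=G-\tfrac12,\quad P=F+F^*=(1-r^2)GG^*.$$
At a scale $\eta$, put
$$n=N\eta,\qquad Q=|G(1-\eta)|,\qquad q=\eta Q,\qquad \hat X=Q^{-1/2}XQ^{-1/2}.$$
Then $q\le1$, and
$$|G(r)|\le CQ\quad(r\le1-\eta),\qquad Q\le C\sum_{i\ge0,\ 2^i\eta\le1}P(1-2^i\eta).\tag7$$

Let $V_a=W_a-\gamma_a$, where $\gamma_a=\tau(PW_a)/\tau(P)$ at $r=1-\eta$. This centring removes a common drift of the levels. Define $\Phi(X)=\sum V_aXV_a$, and
$$v_a=\eta^{1/2}Q^{1/2}V_aQ^{1/2},\qquad \omega=q/\sqrt n,\qquad\Psi(X)=\sum v_aXv_a,$$
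$$\Psi_+(X)=\Psi(X)-\omega\,\mathrm{Tr}(\omega X),\qquad\Psi_-=\sum v_a\otimes v_a,\qquad\mathcal B(X)=\sum v_aXv_b\otimes e_{ba}.$$
Norms of $\Psi$ and $\Psi_+$ are taken on $\mathcal H\otimes\bar{\mathcal H}$.

For GUE noise $\Psi_+$ would vanish. Thus $\Psi_+$ describes the massive modes, while $\Psi_-$ would detect a hidden time-reversal symmetry. The operator $\mathcal B$ controls crossing diagrams, much as the alignment parameter does in [16].

Suppose that $\|\Psi(1)\|\prec1$ and $\mathrm{Tr}\,q\prec n$. Then $\Psi_+$ is a difference of completely positive maps of norm $\prec1$. We interpolate between $p=2$ and $p=\infty$. For $p\ge2$ and an auxiliary space of dimension at most $N$, this gives
$$\begin{aligned}\|(\Psi_+\otimes\mathrm{id})X\|_p&\prec\|\Psi_+\|^{2/p}\|X\|_p,\\ \|((\Psi-\Psi_+)\otimes\mathrm{id})X\|_p&\le N^{2/p}\|n^{-1}\mathrm{Tr}_1(qX)\| .\end{aligned}\tag8$$

We shall follow characteristics of a Brownian motion, as in [17]. Let
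$$dU_t=i\sum V_aU_t\,dB_a-\tfrac12\Phi(1)U_t\,dt .$$
Along $r_t=r_0e^{t/2}$, Itô's formula reads
$$dG=i\sum GV_aR\,dB_a-G(\Phi(F)-\tfrac12)R\,dt .\tag9$$
The $W_a$ commute up to $CK_3^2/N$. By this and (2), the flow started at $U(\Theta)$ satisfies
$$\big\|U_t-e^{-i\gamma\cdot B(t)}\,U\big(\Theta+\textstyle\sum B_a(t)W_a\big)\big\|\le N^{-4/5}\sqrt t\tag{10}$$
with overwhelming probability.

We use the Burkholder inequality in Schatten classes [15, 18]. For fixed $p,s\ge2$, the $L^s$ norm of $\sup_t\|\int_0^t\sum Y_adB_a\|_p$ is at most $C_{p,s}$ times the $L^s$ norm of
$$\Big(\int\big\|\textstyle\sum Y_aY_a^*\big\|_{p/2}+\big\|\sum Y_a^*Y_a\big\|_{p/2}\,dt\Big)^{1/2}.$$
We call the two sums the *variances*. Large $p$ and $s$ give bounds in operator norm with overwhelming probability, also for Gaussian sums.

Fix $\eta_0=t_*^{-10^{-6}}$, and a small $\delta>0$ with $N^{-\delta}\ge\eta_0^{1/50}$. We consider scales with $N^{2\delta}\le n\le N\eta_0$, and put
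$$\rho=\eta_0^{1/50}+n^{-4/5},\qquad p=10^4/\delta,\qquad\Lambda=N^{\delta/(20p)}.$$
Then $\rho^{1/p}\le C\Lambda^{-20}$ and $N^{10/p}\le C\rho^{-1/1000}$.

Let $\theta_0$ be a negative power of $N$. The symbol $\lesssim$ hides $N^{o(1)}$ and an absolutely bounded power of $1/\theta_0$. We take the exponent of $\theta_0$ so small that these factors stay below $\Lambda^{1/2}$.

We say that $U$ satisfies $\mathsf C(\eta)$ if, for all $r\le1-\eta$,
$$\|\Psi_\pm\|_p\prec\rho^{0.9},\qquad\|\Psi_+\|_2\prec n\rho^2,\tag{11}$$
$$\|\mathcal B(\hat G)\|_p\prec\rho^{0.9},\qquad\|\Psi_+(\hat F)\|_p\prec\Lambda\rho^{0.9},\qquad n^{1/p}|\tau(R)|\prec\Lambda^2\rho^{0.9},\tag{12}$$
$$|\partial_r\tau(FV)|\prec\rho^{1.05}\eta^{-1/2},\qquad\tau(Q\Phi(Q))\prec\theta_0^{-1}.\tag{13}$$
Here $\tau(FV)$ is the vector $(\tau(FV_a))_a$, with its Euclidean norm. The condition holds *at all energies* if every $e^{-iE}U$ satisfies it.

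*Massive Modes.* We establish $\mathsf C(\eta_0)$. In this section a quantity is *negligible* if it is $O(N^{-\epsilon/5}\eta_0^{-C})$, with $C$ absolute. Since $\sum_a|\tau(XW_a)|^2\le K_3^{-2}\tau(X^*X)$, the vector $\gamma$ is negligible. So we work here with $V_a=W_a$.

We sum the series for $G$, using (6) for $t\ge t_0$ and trivial bounds for the $O(\log N)$ earlier terms. For $r\le1-\eta_0$ we find that $\tau(R)$ is negligible, and that
$$\|S_d^\pm(P\otimes1)S_d^\pm\|,\quad\|\Phi_d(P)\|,\quad\|\Phi_d(R)\|,\quad\|LG\,\Phi_d(R)\|,\quad\|\Phi_d(R)GL'\|\ \prec1 .\tag{14}$$
By symmetry the corresponding bounds hold on the second factor. By (7), $P$ may be replaced by $Q$.

**Lemma 4.** *For $\eta_0\le\eta\le\eta_0^{1/2}$, we have $\|\Psi_\pm\|\le\eta^{1/40}$ outside probability $N^{-\epsilon/20}$.*

*Proof.* Write $X^\sharp=\bar X$ for the sign $+$ and $X^\sharp=X$ for the sign $-$. For an even function $a$ on $\mathbb T^2$, let $S[a]$ be $S_d^\pm$ with $d$ the Fourier coefficients of $a$. This operator quantizes $a(x-x')$.

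Let $f_i$ be the product Fejér kernel of degree $K_i$, normalized by $f_i(0)=1$. Put $a=f_2(1-f_2)$ and $S=S[a]$. Let $d$ be the coefficients of $a^2$. Then $S^2=S_d^\pm$ up to a negligible error, and $\Phi_d(1)=0$. All resolvents below are taken at $r=1-\eta$.

We first show that
$$\|S(P\otimes P^\sharp)S\|\prec\eta^{-7/8}.\tag{15}$$
Write $S_d^\pm=\sum d_bY_b\otimes Y_b^\sharp$, with $Y_b$ the normalized real and imaginary parts of the $T_k$. With independent standard Gaussians $g_b$, put
$$X=\sum|d_b|^{1/2}g_bY_b,\qquad X'=\sum\mathrm{sgn}(d_b)|d_b|^{1/2}g_bY_b,\qquad J(U)=S(PX'P\otimes G^\sharp)S .$$
Let $\partial$ be the derivative along $U\mapsto e^{isX}U$, so that $\partial G=iGXR$. With $\Sigma=\Phi_d(R)$,
$$\begin{aligned}\mathbb E_g\,\partial J={}&\mp iS(P\otimes G^\sharp)S_d^\pm(P\otimes R^\sharp)S\\&+iS\big((G\Sigma P-R^*\Sigma^*P+P\Sigma R-P\Sigma^*G^*)\otimes G^\sharp\big)S .\end{aligned}\tag{16}$$

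By (14) and $GG^*\le P/\eta$, the operators $S(1\otimes G^\sharp)$ and $(1\otimes G^\sharp)S$ have norm $\prec\eta^{-1/2}$. So do $S(P\otimes1)$ and its adjoint. In each of the last four terms of (16), one $S$ absorbs $\Sigma$ together with its neighbouring resolvent, by (14). The other $S$ absorbs $G^\sharp$, and $\|P\|\le2/\eta$. These terms are therefore $\prec\eta^{-3/2}$.

Next we show $\|J\|\prec\eta^{-1}$. For the column variance, expand the left factor $P$ in powers $U^t$. Powers with $|t|\ge t_0$ stand between $S$ and a column, so they are negligible by (6). Each remaining power contributes at most $C\|S(1\otimes G^\sharp)\|\,\|(P\otimes1)S\|\prec\eta^{-1}$ to the square root of the variance. For the row variance, expand the right factor $P$ instead.

Also $\|\partial^2J\|\prec\eta^{-5/2}$. Indeed $\|S(Q\otimes Q^\sharp)S\|\prec\eta^{-1}$. Each of the three insertions costs $\|Q^{1/2}XQ^{1/2}\|\prec\eta^{-1/2}$, or the same with $X'$, because $\|\Phi_{|d|}(Q)\|\prec1$.

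By invariance and (2), these two bounds also hold at $e^{isX}U$, for each $s\le1$, outside probability $CN^{-\epsilon/10}$. On the exceptional event we use the trivial bound $\eta^{-C}\|X\|^C$. Taylor's formula with step $s=\eta^{3/4}$, followed by Markov's inequality, gives
$$\|\mathbb E_g\partial J\|\prec s^{-1}\eta^{-1}+s\eta^{-5/2}\prec\eta^{-7/4}$$
outside probability $N^{-\epsilon/15}$.

Put $Z=S(P\otimes G^\sharp)S$, so that $\|Z\|\prec\eta^{-1}$. Up to a phase and a negligible error, the first term of (16) is $Z^2-ZS(P\otimes1)S$. Hence $\|Z^2\|\prec\eta^{-7/4}$. But
$$Z+Z^*=S(P\otimes(P^\sharp+1))S\ge0 .$$
For such operators Kato's inequality [19] states $\|Z\|^2\le2\|Z^2\|$. This proves (15).

We now combine (15) with the dynamics. Let $\Pi=S[\chi]$, where $\chi$ is an even bump equal to one on $|x|\le c/K_2$ and supported in $|x|\le2c/K_2$. Put $\mathcal U=U\otimes U^\sharp$.

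By (1), the symbol of $\mathcal U^{-1}\Pi\,\mathcal U-\Pi$ is supported where $|x-x'|\asymp c/K_2$. There $a(x-x')$ is bounded below. So this operator is a bounded operator times $S$, up to a negligible error. Also $\|(1-\mathcal U)(P\otimes P^\sharp)^{1/2}\|\le C$. Hence $Y=\Pi(P\otimes P^\sharp)^{1/2}$ satisfies
$$\|\mathcal UY-Y\|\prec\eta^{-7/16}.$$

The operator $(1-S[f_1])\Pi$ is negligible, and so is $(1-\Phi_*)\Pi$ for the sign $+$. For the sign $+$, we get $\|\mathcal EY-Y\|\prec\eta^{-7/16}$, and Lemma 1 applies. For the sign $-$, we get $\|S[f_1]\mathcal U^{t_0}S[f_1]Y-Y\|\prec\eta^{-7/16}$, and (6) applies.

Let $\Pi^\circ$ be $\Pi$, with the projection onto the identity matrix subtracted for the sign $+$. In both cases
$$\|\Pi^\circ(P\otimes P^\sharp)\Pi^\circ\|\prec\eta^{-7/8}.$$
As functions of the two eigenphases,
$$Q\otimes Q^\sharp\le C\eta^{-1/15}P\otimes P^\sharp+C\eta^{-29/30}(Q\otimes1+1\otimes Q^\sharp).$$
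With (14), this gives $\|\Pi^\circ(Q\otimes Q^\sharp)\Pi^\circ\|\prec\eta^{-29/30}$.

Finally, $\sum W_a\otimes W_a^\sharp$ quantizes a Dirichlet kernel, which is $O(K_2/K_3)$ where $\chi\ne1$. Remove its component along the identity matrix for the sign $+$. The result is unchanged, up to a negligible error, when $\Pi^\circ$ is placed on both sides of it. Thus $\|\Psi_\pm\|\prec\eta^{1/30}$. ∎

**Lemma 5.** *$U(\Theta)$ satisfies $\mathsf C(\eta_0)$ at all energies, outside probability $N^{-c}$.*

*Proof.* A net of energies of spacing $\eta_0$ suffices for Lemma 4 and for the estimate below, since $Q$ changes by a bounded factor between neighbours.

Lemma 4 gives the first bound of (11). The second follows from $\|\Psi_+\|_2\le CN/(\eta_0K_3)$. The bounds (13) and the last bound of (12) follow from (14) and from orthogonality of the $W_a$.

In the first two bounds of (12), powers $U^t$ with $t\ge t_0$ are negligible. It remains to show that
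$$\|Lq^{1/2}\|\prec\eta_0^{1/12}$$
for $L=\mathcal B_0(U^s)$ with $0\le s<t_0$, and for $L=\Phi(U^s)$ with $1\le s<t_0$. For these operators $\tau_1L^*L$ is negligible.

Run (9) with $\gamma=0$ up to time $\eta_1=\eta_0^{1/2}$, keeping $L=L(U)$ fixed. At time $t$ consider $r\le1-\eta_t$, where $1-\eta_t=(1-\eta_0)e^{(t-\eta_1)/2}$. By invariance and (10), Lemma 4 and (14) hold for $U_t$ at each fixed time, outside probability $CN^{-\epsilon/20}$. The exceptional events contribute at most $O(1)$ to the $L^{100}$ norms below.

Choose $p_0$ with $N^{2/p_0}\le\eta_0^{-1/100}$. Let $y$ be the supremum over $t$ and $r$ of the $L^{100}$ norm of $\|LG_tL^*\|_{p_0}$. By (7), the $L^{100}$ norm of $y_t=\|LQ_tL^*\|_{p_0}$ is $\prec y$. Here $Q_t$ is the weight of $U_t$ at scale $\eta_t$.

The initial value is $O(\eta_1^{-1})$ in norm. Since $\|L(U_t)-L\|\prec\eta_1^{1/2}$, (14) gives $\|LG_t\Phi(R_t)\|\prec\eta_1^{1/2}/\eta_t$. So the integrated drift is $\prec\eta_0^{-3/4}$ in norm.

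The row variance is $LG\,(\Phi\otimes\mathrm{id})(RL^*LR^*)\,G^*L^*$, and the column variance is analogous. Use Hölder's inequality and (8) with the weight $Q_t$. The $\|\cdot\|_{p_0/2}$ norm of each variance is then
$$\prec\eta_t^{-1}y_t\big(\eta_0^{1/(40p_0)}y_t+1\big).$$
It follows that $y\prec\eta_0^{-0.76}+\eta_0^{1/(80p_0)}y+y^{1/2}$. Hence $y\le\eta_0^{-4/5}$.

By Markov's inequality, $\|LQ_{\eta_1}L^*\|\le\eta_0^{-5/6}$ outside probability $\eta_0^3$. We may replace $L$ by $L(U_{\eta_1})$, and take a union over $s$ and the net of energies. Invariance transfers the result from $U_{\eta_1}$ to $U(\Theta)$. ∎

*Change of Scale.* From here on, no property of the classical map is needed.

**Lemma 6.** *Let $\theta_0\le\theta\le1$ and $\theta n\ge N^{2\delta}$. If $U(\Theta)$ satisfies $\mathsf C(\eta)$ at all energies outside probability $O(N^{-c})$, then it satisfies $\mathsf C(\theta\eta)$ at all energies outside probability $O(N^{-c}+N^{-1/20})$.*

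The lemma is applied a bounded number of times, so the factors hidden in $\prec$ do not accumulate.

*Proof.* Fix a $U$ satisfying $\mathsf C(\eta)$. Its objects $Q,q,V_a,v_a,\Psi$ stay fixed throughout, and hats always refer to this $Q$. Run (9) for $0\le t\le3\eta$, on the range
$$r\le1-\eta_t=(1-\theta\eta)e^{(t-3\eta)/2}.$$
At $t=0$ this lies in the range of $\mathsf C(\eta)$. In the time $s=t/\eta$, with standard Brownian motions $b_a$,
$$d\hat G=i\sum\hat Gv_a\hat R\,db_a-\hat G\,\Xi\,\hat R\,ds,\qquad\Xi=\Psi_+(\hat F)+\tau(R)q .\tag{17}$$
The *increment* of a function $Y_t(r)$ is $Y_t(r)-Y_0(re^{-t/2})$. Estimates are made uniform in $r$ by a net of polynomial size.

**(a) Initial data.** Conditions (12), (13) and (7) give
$$\mathrm{Tr}\,q\prec n,\quad\|\omega\|_2\le C,\quad\|q\|_p\le Cn^{1/p},\quad\|\Psi(1)\|\prec1,\quad\mathrm{Tr}\,\Psi(1)\lesssim n .$$
Let $\Gamma_{ab}=n^{-1}\mathrm{Tr}\,v_av_b$. The nonzero spectrum of $n\Gamma$ is that of $\sum|v_a\rangle\langle v_a|$, which is $\Psi$ with its four indices regrouped. The regrouping turns $\Psi-\Psi_+$ into $\omega\otimes\bar\omega$ and preserves $\|\cdot\|_2$. Hence $\|\Gamma\|\le n^{-2}+n^{-1}\|\Psi_+\|_2\prec\rho^2$. Expanding the squares, we get
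$$n^{-1}\|\mathrm{Tr}_1\Psi_\pm^2\|\prec\rho^2,\qquad n^{-1}\|\mathrm{Tr}_1\mathcal B(X)^*\mathcal B(X)\|\prec\rho^2\|X\|^2 .\tag{18}$$

**(b) A priori bound.** Let $Q''$ be the weight of $U$ at scale $\eta''=N^\varsigma\eta$, with $\varsigma$ small. By (12), $\eta''\|Q''^{1/2}\Phi(Q'')Q''^{1/2}\|\le C\log N$. Also $U_tU^{-1}-1-i\sum B_aV_a$ has norm $\prec\eta$. Therefore
$$\|Q''^{1/2}(U_t-U)Q''^{1/2}\|\le N^{-\varsigma/3}.$$
The Neumann series gives $P_t(r)\le CQ''$ for $r\le1-\eta''$. With (7), we obtain
$$|G_t(r)|\prec\Big(1+\frac\eta{1-r}\Big)Q .\tag{19}$$
Thus $\|\hat G\|\lesssim1$. For $j=1,2$ we also get $\eta^j\|\partial_r^j\hat G\|_2\lesssim\sqrt n$ and $\eta^j|\partial_r^j\tau(R)|\lesssim1$.

We shall use the following interpolation. If $|Y|\le A_0$ and $\eta^2|\partial_r^2Y|\le A_2$ on the range of $r$, then
$$\eta|\partial_rY|\le C(A_0+\sqrt{A_0A_2}).\tag{20}$$

**(c) The bounds (12).** Stop the process when one of the three quantities in (12) exceeds $\Lambda^{1/4}$ times the right-hand side written there. Before that time, $\|\Xi\|_p\le\Lambda^3\rho^{0.9}$.

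For $\mathcal B(\hat G)$, the column variance is
$$(\Psi\otimes\mathrm{id})\big(\hat R^*\mathcal B(\hat G)^*\mathcal B(\hat G)\hat R\big),$$
and the row variance is analogous. By (8) and (18), the martingale is $\lesssim\Lambda^{-19}\rho^{0.9}+N^{2/p}\rho$.

The drift of $\mathcal B(\hat G)$ is $-\mathcal B(Y)$, with $Y=\hat G\Xi\hat R$. We have
$$\mathcal B(Y)^*\mathcal B(Y)=(\Psi\otimes\mathrm{id})(X),\qquad X=\sum Y^*v_av_bY\otimes e_{ab}.$$
Here $\|X\|_{p/2}=\|\Psi(YY^*)\|_{p/2}\prec\|Y\|_p^2$, and $\|n^{-1}\mathrm{Tr}_1X\|\prec\rho^2\|Y\|^2$. By (8) the drift is $\lesssim\Lambda^{-17}\rho^{0.9}$. So the increment of $\mathcal B(\hat G)$ is at most $\rho^{0.9}$.

For $\Psi_+(\hat F)$, the column of martingale coefficients $(\Psi(\hat Gv_c\hat R))_c$ equals $\mathcal B(\hat G)\hat R$ times the column $(v_a)_a$. It is $\lesssim\Lambda^{1/4}\rho^{0.9}$, and so is the corresponding row. The subtracted term is $\lesssim N^{1/p}\rho$, by the bound on $\Gamma$. The drift $\Psi_+(\hat G\Xi\hat R)$ is $\lesssim\Lambda^{-17}\rho^{0.9}$, by (8). So the increment is at most $\Lambda\rho^{0.9}$.

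For $\tau(R)=n^{-1}\mathrm{Tr}(q\hat R)$, the martingale is $\lesssim\rho$. By Hölder's inequality, the term $\Psi_+(\hat F)$ contributes $\lesssim n^{-1/p}\Lambda^{5/4}\rho^{0.9}$ to the drift. The remaining drift is $-\eta\,\tau(R)\,r\partial_r\tau(R)$, which is $\lesssim\rho^{1.2}$ by (20). So the increment of $n^{1/p}\tau(R)$ is at most $\Lambda^2\rho^{0.9}$.

With overwhelming probability the process is therefore never stopped, and (12) holds throughout. In particular $\|\Xi\|\le\rho^{0.8}$. Since $\Psi$ is positive, $\|\Xi\|_1\lesssim\mathrm{Tr}\,\Psi(1)+\mathrm{Tr}\,q\lesssim n$. Hence $\|\Xi\|_2\lesssim\rho^{0.4}\sqrt n$.

**(d) Products of two resolvents.** Put $\mathcal A=|\Psi_+|^{1/2}$, and consider the vectors
$$\mathbf l=\eta^{-1/2}\tau(FV)=\big(n^{-1}\mathrm{Tr}\,\hat Fv_a\big)_a,\qquad\mathbf x=n^{-1/2}\mathcal A\hat F .$$

The martingale part of $\mathbf l$ is $\lesssim\|\Psi\|_2/n\prec\rho^2+1/n$. Its drift is $\lesssim\|\Gamma\|^{1/2}\|\Xi\|_2/\sqrt n\lesssim\rho^{1.4}$. So its increment is $\lesssim\rho^{1.25}$. Since $\eta^2|\partial_r^2\mathbf l|\lesssim\rho$, (20) bounds $\eta\partial_r$ of the increment by $\lesssim\rho^{1.125}$.

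The quadratic variation of $\mathbf x$ is $\lesssim\|\Psi_+\|_p\|\Gamma\|_{p/(p-1)}$. As $\mathrm{Tr}\,\Gamma\lesssim1$, this is $\lesssim\rho^{0.9+2/p}$. The drift of $\mathbf x$ is $\lesssim\rho^{0.85}$. So the increment of $\mathbf x$, and $\eta\partial_r$ of that increment, are $\lesssim\Lambda^{-10}\rho^{0.45}$.

Let $Z$ be one of the following products at two parameters $r_1,r_2$, or its adjoint:
$$G_1R_2=r_2\frac{F_1-F_2}{r_1-r_2},\qquad G_1G_2^*=\frac{F_1+F_2^*}{1-r_1r_2},\qquad R_1^*R_2=r_1r_2G_1^*G_2 .$$
At time zero, $|\tau(ZV)|\prec\rho^{1.05}\eta^{-1/2}$. This follows from (13) and from the centring $\mathrm{Re}\,\tau(FV)=0$ at $r=1-\eta$. Also $\eta\|\hat Z\|_2\le C\sqrt n$ at time zero.

Along characteristics the factor $(1-r_1r_2)^{-1}$ grows by at most $C\eta/\eta_t$. The increment bounds therefore give, at all times,
$$|\tau(ZV)|\lesssim\rho^{1.05}\eta^{-1/2},\qquad n^{-1/2}\eta\|\mathcal A\hat Z\|_2\prec\rho^{0.45}\,\eta/\eta_t .\tag{21}$$

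**(e) The first bound of (11).** Let $\mathsf N$ be the sum of $\hat P_t$ along the characteristics ending at $r=1-2^i\theta\eta$, $i\ge0$. Put $\mathcal N=\mathsf N\otimes\mathsf N^\sharp$, and now let $\mathcal A=|\Psi_\pm|^{1/2}$. We claim that at the final time
$$\|\mathcal A\mathcal N\mathcal A\|_p\prec\rho^{0.9}/\theta .\tag{22}$$
The initial value is $\prec\rho^{0.9}$. The terms containing $\Xi$ are $\lesssim\rho^{1.7}$.

By Hölder's inequality, each variance is $\lesssim\rho^{0.9}\|(\Psi\otimes\mathrm{id})X\|_p$. Here $X$ is $|\Psi_\pm|$ conjugated by a tensor product of operators of norm $\lesssim1$, and $\Psi$ may act on either factor. We apply (8).

The partial trace in (8) is $\lesssim\|\mathrm{Tr}_1(\varrho|\Psi_\pm|)\|$, where $\varrho\ge0$, $\mathrm{Tr}\,\varrho\lesssim1$ and $\|\varrho\|\lesssim1/n$. By the Kadison–Schwarz inequality and (18), it is $\lesssim\rho$. So the martingale is $\lesssim\Lambda^{-10}\rho^{0.9}$.

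There remains the covariation of the two tensor factors. It inserts $\sum v_c\otimes v_c^\sharp$ between hatted resolvents. The part $\Psi_\pm$ of this insertion contributes $\lesssim\rho^{1.8}$.

For the sign $+$ there is also the part $\Psi-\Psi_+$. It gives operators of rank one, built from two vectors of the form $n^{-1/2}\eta\mathcal A\hat Z$. By (21) they contribute
$$\prec\rho^{0.9}\int(\eta/\eta_t)^2ds\prec\rho^{0.9}/\theta .$$
This proves (22).

**(f) The second bound of (11).** We claim that, for the sign $+$,
$$\mathrm{Tr}(\mathcal N\Psi_+\mathcal N\Psi_+)\prec n^2\rho^4 .\tag{23}$$
This holds initially. The terms containing $\Xi$ are $\lesssim\rho^{0.8}n^2\rho^4$. For unit vectors $x,y$ we have $\sum_c|\langle x,v_cy\rangle|^2\le\|\Psi_+\|+1/n$. So the martingale is $\lesssim\rho^{0.45}n^2\rho^4$.

The covariations are of three kinds.

1. *The two tensor factors of one $\mathcal N$.* The part $\Psi_+$ contributes $\lesssim\rho^{0.9}n^2\rho^4$. The part of rank one contributes $\lesssim\|\Psi_+\|^2\prec\rho^{1.8}$, which is at most $n^{-0.2}n^2\rho^4$.

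2. *Opposite tensor factors of the two $\mathcal N$.* The map $X\mapsto\sum(v_c\otimes1)X(1\otimes\bar v_c)$ has norm $\|\Psi_-\|$ with respect to $\|\cdot\|_2$. So these terms are $\lesssim\rho^{0.9}n^2\rho^4$.

3. *The same tensor factor of the two $\mathcal N$.* These terms have the form $\mathrm{Tr}[(\Psi\otimes\mathrm{id})(X_1)X_2]$, with $\|X_i\|_2\lesssim n\rho^2$. The part $\Psi_+$ is bounded as before. The other part is at most $\prod_i\|\mathrm{Tr}_1(\omega X_i)\|_2$. Up to a factor of norm $\lesssim1$, each partial trace is
$$\sqrt{n\eta}\sum_a\tau(ZV_a)\bar v_a$$
plus a term that is $\lesssim1/n$ in $\|\cdot\|_2$. By (21) and the bound on $\Gamma$, its norm is $\lesssim n\rho^{2.05}$.

Every increment is smaller than $n^2\rho^4$, which proves (23).

**(g) Conclusion.** Let $U'$ be any unitary within $\eta N^{-1/4}$ of $U_{3\eta}$. Its hatted resolvents, and their scaled derivatives, differ from those of $U_{3\eta}$ by $\lesssim N^{-1/4}$ in norm and by $\lesssim N^{-1/4}\sqrt n$ in $\|\cdot\|_2$. So the estimates above hold for $U'$.

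Let $Q'$ and $q'$ be the weights of $U'$ at scale $\theta\eta$. Then $q'\prec q$ by (19), and $\hat Q'\le C\mathsf N$ by (7). We first keep the old $V_a$.

The bound $q'\prec q$ and part (c) give (12) at the new scale. The new operators $\Psi'_\pm$ satisfy
$$\|\Psi_\pm'\|_p\le C\theta\|\mathcal A\mathcal N\mathcal A\|_p,\qquad\|\Psi_+'\|_2^2\le C\theta^2\,\mathrm{Tr}(\mathcal N\Psi_+\mathcal N\Psi_+).$$
So (22) and (23) give (11). Part (d) gives the first bound of (13).

For the second bound of (13), expand both factors $Q'$ by (7). Pairs of scales that are both at least $\eta$ contribute $\prec\tau(Q\Phi(Q))$, by (19). If $P_i$ has scale below $\eta$, then $\mathrm{Tr}\,\hat P_i\prec n/\theta$ by (19), while $\|\Psi(\hat P_j)\|\le C$ by (c). Such a pair contributes $n^{-1}\mathrm{Tr}\,\hat P_i\Psi(\hat P_j)\prec\theta^{-1}$.

We now recentre. By (21), the vector $\gamma$ changes by $\sqrt\eta\,u$ with $|u|\lesssim\rho^{1.05}$. This replaces $v_a$ by $v_a-u_aq$. The Schatten norms of order $p$ change by $\lesssim N^{2/p}|u|$, and $\|\Psi_+'\|_2$ changes by $\lesssim n(\rho|u|+|u|^2)$. The derivative in (13) changes by $\lesssim\rho^{0.4}|u|\eta^{-1/2}$. The last trace in (13) at most doubles, up to an error $\lesssim|u|^2$. Hence $U'$ satisfies $\mathsf C(\theta\eta)$.

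Finally, apply this to $e^{-iE}U(\Theta)$, with the same Brownian motions, for $E$ in a net of spacing $N^{-10}$. By (10), the result concerns $U(\Theta+\sum B_aW_a)$ at the energy $E+\gamma(E)\cdot B$. This is a circle map of degree one with Lipschitz constant at most $N^4$. So the image of the net is $O(N^{-6})$-dense, and the freedom in $U'$ covers all energies. Invariance completes the proof. ∎

*Equivalence.* We compare with the GUE by means of the following theorem of Landon, Sosoe and Yau [20], in its complex Hermitian form.

> Let $H$ be deterministic with $\|H\|\le N^C$. Suppose $c\le\mathrm{Im}\,\tau((H-w)^{-1})\le C$ for $|\mathrm{Re}\,w|\le g_1$ and $g_0\le\mathrm{Im}\,w\le10$. Suppose $N^{\sigma-1}\le g_0$, $g_1\le N^{-\sigma}$ and $g_0N^\sigma\le t\le N^{-\sigma}g_1^2$, for some $\sigma>0$. Add to $H$ a GUE matrix $B'$ with $\mathbb EB'XB'=t\,\tau(X)$. Then the correlation functions at energy $0$, rescaled by the density of the free convolution, converge to those of the GUE.

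Choose $n=N\eta$ with $n^{-4/5}=\eta_0^{1/50}$. Put $\nu=n^\alpha$, with $\alpha$ a small absolute constant, and define $\delta$ by $N^{2\delta}=\nu^{1/2}$. By Lemmas 5 and 6, outside probability $N^{-c}$, the operator $U=U(\Theta)$ satisfies $\mathsf C$ at all energies on the three scales
$$\eta,\qquad\eta_2=\nu^2/N,\qquad\nu^{1/2}/N .$$
Fix such a $U$. Consider one energy window, rotated to $[-\eta,\eta]$, and use its $V_a$ throughout. We have $\|\Psi_+\|_2^2\prec n^{-6/5}$.

A subscript $x$ denotes objects formed from $e^{-ix}U$ at scale $\eta_2$, with these same $V_a$. Brackets denote the average over $|x|\le\eta$. At an eigenphase $\vartheta$,
$$Q_x/Q\le C\Big(1+\frac\eta{\eta_2+|\vartheta-x|}\Big).$$
Hölder's inequality in the eigenbasis gives
$$\big\langle\|\Psi_{+,x}\|_2^2\big\rangle\le C(\eta/\eta_2)\|\Psi_+\|_2^2\prec n^{-1/5}.$$

Next write $F_x=F(1-\eta)+F'_x$, where $|F'_x|\le C\eta QQ_x$. Since $q_x\le Cq$, (12) bounds the contribution of $F(1-\eta)$ to $\Psi_{+,x}(\hat F_x)$ by $n^{-1/2}$.

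For the second term, $\|F_x'/Q\|_2^2\le Cn^2/\nu^2$. The product of $q_x/q$ at any two eigenphases has average $O(\nu^2/n)$. By the Cauchy–Schwarz inequality, the mean square of this contribution is $O(n\|\Psi_+\|_2^2)$. Hence, for all but a fraction $o(1)$ of the $x$,
$$\|\Psi_{+,x}\|_2+\|\Psi_{+,x}(\hat F_x)\|\le n^{-1/20}.\tag{24}$$

For such $x$ we have $\|\Gamma_x\|\le C$. So the centring at $(x,\eta_2)$ differs from ours by $O(\sqrt{\eta_2})$. Condition $\mathsf C(\eta_2)$ then gives $\|\Psi_x(1)\|\prec1$ and $\mathrm{Tr}\,\Psi_x(1)\le\nu^4$.

Write $e^{-ix}U=\mathcal C(H)$, where $\mathcal C(H)=(1+iH/2)(1-iH/2)^{-1}$. After discarding a further fraction $o(1)$ of the $x$, we have $\|H\|\le N^4$. For $r=(2-y)/(2+y)$,
$$(H+iy)^{-1}=-i\,\frac{F(r)-y/4}{1-y^2/4},\tag{25}$$
with $F$ formed from $e^{-ix}U$.

The bound on $\tau(R)$ at the finest scale gives $\tau((H-w)^{-1})=-(w+2i)^{-1}+o(1)$. This holds for $|\mathrm{Re}\,w|\le1$ and $2\nu^{1/2}/N\le\mathrm{Im}\,w\le10$. So the quoted theorem applies with $t=\nu/N$, and the limiting density at $0$ is $1/2\pi$.

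Let $B=\sqrt t\sum g_aV_a$, with standard Gaussians $g_a$, and put $H_s=H+\sqrt s\,B+\sqrt{1-s}\,B'$. In this paragraph hats refer to $Q_x$. With overwhelming probability, $Q_x^{1/2}(H_s-H)Q_x^{1/2}$ has norm $\prec\nu^{-1/2}$ and Hilbert–Schmidt norm at most $\nu^C$.

Let $\mathcal G=(H_s-w/N)^{-1}$ with $|w|\le C$, and let $\mathcal G_0$ be (25) at $r=1-\eta_2$. The Neumann series at that point, followed by the resolvent identity, gives
$$\|\hat{\mathcal G}\|+\|\hat{\mathcal G}-\hat{\mathcal G}_0\|_2+N^{-1}\|\widehat{\mathcal G^2}\|_1\le(\nu/|\mathrm{Im}\,w|)^C .$$

Express $\mathrm{Tr}f(NH_s/2\pi)$ by the Helffer–Sjöstrand formula. Differentiate $\mathbb E\exp(i\,\mathrm{Tr}f(NH_s/2\pi))$ in $s$, and integrate by parts in the Gaussian variables. Only the difference of the two covariances appears, and it produces two kinds of term.

The first kind is
$$\frac t{N\eta_2}\,\mathrm{Tr}\big[\widehat{\mathcal G^2}\,\Psi_{+,x}(\hat{\mathcal G})\big].$$
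The second kind is $t/(N^2\eta_2)$ times a matrix element of the regrouped $\Psi_{+,x}$ between two vectors $\widehat{\mathcal G^2}$. By (24) and (25), both are at most $(\nu/|\mathrm{Im}\,w|)^Cn^{-1/20}$. The almost analytic extension of $f$ absorbs the powers of $\mathrm{Im}\,w$.

For small $\alpha$, therefore, $H_1=H+B$ has the same limiting statistics at $0$ as $H+B'$, namely those of the sine process.

To return to unitary operators, write $\mathcal C(B)\mathcal C(H)=\mathcal C(H')$. A direct computation gives
$$H'^{-1}=(1+iB/2)H_1^{-1}(1+iB/2)^*-B/4 .$$
We have $\|B\|\prec\sqrt t$ and $\|\mathcal C(B)-e^{iB}\|\prec t^{3/2}$. By the inequalities of Ostrowski and Weyl, the eigenvalues of $H_1$ within $C/N$ of zero match the eigenphases of $e^{iB}e^{-ix}U$ up to $N^{-4/3}$.

Let $\bar X$ be the average of $\exp(i\sum f)$ for $e^{iB}U$ over the energies in our window. We have shown that $\mathbb E_g\bar X=X_f^{\rm sine}+o(1)$, uniformly in $U$ and in the window.

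It remains to control the fluctuations of $\bar X$. Its derivative in $g_a$ is $\sqrt t\,\mathrm{Tr}(V_aY)$, up to a commutator term of size $O(tK_3^3)$. Here $Y$ is a function of $e^{iB}U$, bounded by $C/\eta$ and supported on the eigenphases in $[-2\eta,2\eta]$. The argument for (19) gives $\|\hat Y\|_2^2\prec n$, with hats again at scale $\eta$. The Gaussian Poincaré inequality yields
$$\mathrm{Var}\,\bar X\prec t\,\eta^{-1}n^2\|\Gamma\|\prec\nu n^{-3/5}.$$

Finally, partition the circle into such windows, and use the same $g_a$ for all of them. Each $\bar X$ is a window average for the single operator $e^{i\sqrt t\sum g_aW_a}U$, with the window shifted by $\sqrt t\,\gamma\cdot g$. For adjacent windows the vectors $\gamma$ differ by $O(\sqrt{\eta\|\Gamma\|})$. So adjacent shifts differ by $o(\eta)$, and the shifted windows tile the circle up to a fraction $o(1)$.

Average the deviations over the windows and apply Markov's inequality. This shows that $X_f$ for this operator is within $\lambda/2$ of $X_f^{\rm sine}$, outside probability $N^{-c}$. By (2) and invariance, the same holds for $U(\Theta)$ with tolerance $\lambda$. The Proposition and the Theorem are proved. ∎

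*Discussion.* We have obtained the BGS conjecture, at the scale of the level spacing, for fixed $C^\infty$ chaotic systems in their standard quantization. The scope of the result is as follows.

(i) The perturbations break time-reversal invariance, so the limit is the GUE. The orthogonal class studied in [5] is not covered, because the proof needs $\Psi_-$ to be small.

(ii) The systems are maps of the two-torus near a cat map. Hyperbolicity enters only through Lemma 1. We make no claim for geodesic flows or billiards.

(iii) The statement holds almost surely, for a measure whose Fourier coefficients decay faster than any power but at a rate that we have not computed. It identifies no explicit map and does not cover analytic ones. Some genericity assumption is needed, since the cat map itself is not universal [10].

(iv) A set of dimensions of density zero is excluded, and the convergence is in distribution rather than in moments.

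On graphs, the massive modes are suppressed by the classical gap. Here that gap is used only down to the scale $\eta_0$. Below it, the smallness of $\Psi_\pm$ is propagated by the quantum dynamics itself. This is why $N^\epsilon$ parameters suffice for every $\epsilon>0$, and why the Hamiltonian can be smooth.
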